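\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\X{\mathcal X}
\def\J{\mathcal J}
\def\LL{\mathcal L}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\sym}{sym}

\title{Zeros and mass of individual Hecke eigenforms near the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Hecke eigenforms of large weight $k$ for $\mathrm{PSL}_2(\Z)$ on the
shrinking neighbourhoods $\Im z>H$ of the cusp. We prove unconditionally that
the zeros of \emph{every} eigenform equidistribute there whenever
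$H=o(\sqrt k)$, that is, down to half the Planck scale. This range is optimal
up to a factor $\sqrt{\log k}$. We also show that the mass equidistributes at
all heights $H\le k^{1-\e}$, to any prescribed accuracy, for all but
$O(\log\log K)$ eigenforms of weight at most $K$.
\end{abstract}

\maketitle

\section{Introduction}

Berry's random wave model \cite{Berry} predicts that an eigenfunction of large
eigenvalue on a hyperbolic surface is evenly spread at all scales larger than
its wavelength. For Hecke--Maass forms on the modular surface and sets of fixed
size this is a theorem of Lindenstrauss \cite{Lin} and Soundararajan
\cite{Sou}. For sets which shrink like a power of the eigenvalue, most known
results either assume the Lindel\"of hypothesis, as in \cite{Young}, or average
over the eigenfunctions. In this paper we solve one problem of this kind, for
holomorphic forms, with no hypothesis and no average.

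\subsection{Mass and zeros of holomorphic Hecke cusp forms}
Let
\[
 f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz),\qquad \lambda_f(1)=1,
\]
be a cuspidal Hecke eigenform of weight $k$ for $\mathrm{PSL}_2(\Z)$. Let
$\nu=\frac3\pi y^{-2}dx\,dy$ be the uniform probability measure on the modular
surface, and let $\mu_f$ be the probability measure proportional to
$y^k\abs{f(z)}^2\nu$. Holowinsky and Soundararajan \cite{HS} proved that
$\mu_f\to\nu$ as $k\to\infty$. By work of Rudnick \cite{Rud} it follows that
the roughly $k/12$ zeros of $f$ also equidistribute with respect to $\nu$.

Lester, Matom\"aki and Radziwi\l\l{} \cite{LMR} extended the result on zeros to
discs with a fixed centre whose area is a small negative power of $\log k$.
Under the generalized Lindel\"of hypothesis they reached area $k^{-1/4+\e}$.

\subsection{Shrinking neighbourhoods of the cusp}
For $H\ge1$ let
\[
 B_H=\{x+iy: x\in\R/\Z,\ y>H\}.
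\]
This is a neighbourhood of the cusp of area $1/H$, so one expects it to contain
about $k/(4\pi H)$ zeros. A test function $\psi$ on $B_1$ is moved to $B_H$ by
$M_H\psi(x+iy)=\psi(x+iy/H)$.

Nordentoft, Petridis and Risager \cite{NPR} showed that for
$H=(k-1)^\theta$ with $\theta<1$ the mass equidistributes on $B_H$ for a
density one set of eigenforms, and that this fails at the Planck scale
$\theta=1$. They also found that the quantum variance has a phase transition at
half the Planck scale, $\theta=1/2$.

The same height governs the zeros. Ghosh and Sarnak \cite{GS} conjectured that
above height $\sqrt{k\log k}$ almost all zeros are \emph{real}, meaning that
they lie on the lines $x=0$ and $x=1/2$. By \cite[Theorem 1.5]{LMR}, for every
$\e>0$ and $\sqrt{k\log k}<H<\delta(\e)k$, all but a proportion $\e$ of the
eigenforms of weight $k$ have a proportion at least $c(\e)>0$ of their zeros in
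$B_H$ on each of these lines. So equidistribution of zeros is false in that
range. Below it, we know of no unconditional equidistribution result in the
literature which applies to every eigenform when $H$ is a positive power of $k$.

\subsection{Equidistribution of zeros down to half the Planck scale}
Our main result covers this lower range. Zeros are counted with multiplicity.

\begin{thm}\label{thm:zeros}
Let $f$ run through any sequence of Hecke eigenforms of weight $k\to\infty$,
and let $1\le H=o(\sqrt k)$. Then, uniformly for $0\le x_1<x_2\le1$,
\[
 \#\{\rho\in B_H: f(\rho)=0,\ x_1\le\Re\rho<x_2\}
 =(x_2-x_1+o(1))\frac{k}{4\pi H}.
\]
\end{thm}

By the result just quoted, the range of $H$ is optimal up to a factor
$\sqrt{\log k}$. In particular, for no sequence of eigenforms does the
phenomenon of Ghosh and Sarnak begin before half the Planck scale.

\begin{cor}
In the situation of Theorem \ref{thm:zeros}, the proportion of real zeros among
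the zeros of $f$ in $B_H$ tends to $0$.
\end{cor}

We deduce Theorem \ref{thm:zeros} from a finer statement, which compares $f$
with the largest term of its Fourier expansion. Put
\[
 U(y)=\max_{n\ge1}\log\abs{\lambda_f(n)n^{(k-1)/2}e^{-2\pi ny}}.
\]

\begin{thm}\label{thm:log}
In the situation of Theorem \ref{thm:zeros} we have, for every fixed $A\ge2$,
\[
 \int_{H/A}^{AH}\int_0^1\bigl\lvert\log\abs{f(x+iy)}-U(y)\bigr\rvert\,dx\,dy
 =o(k/H).
\]
\end{thm}

The proof uses only the Hecke relations and Deligne's bound for $\lambda_f$.
For $H=1$ it gives the equidistribution of zeros on the modular surface without
appealing to \cite{HS}.

\subsection{Mass equidistribution down to the Planck scale}
For a given $\theta$, the variance bound of \cite{NPR} allows about
$K^{\max(9/5,1+\theta)}$ exceptions to mass equidistribution among the
$\asymp K^2$ eigenforms of weight at most $K$. We reduce this to
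$\log\log K$, for all scales at once.

\begin{thm}\label{thm:mass}
Let $\psi$ be continuous with compact support in $B_1$, and let $0<\e<1$. For
every $K\ge2$, all but $O_{\psi,\e}(1)$ of the Hecke eigenforms of weight
$k\in[K,K^2]$ satisfy
\[
 \abs{\mu_f(M_H\psi)-\nu(M_H\psi)}\le\frac\e H
 \qquad\text{for all }1\le H\le k^{1-\e}.
\]
In particular there are $O_{\psi,\e}(\log\log K)$ exceptions of weight at most
$K$, for $K\ge 3$.
\end{thm}

\begin{rem}
We are not able to remove the exceptions in Theorem \ref{thm:mass}. The mass at
height $H$ is governed by the $\lambda_f(n)$ with $n\asymp k/H$, and we cannot
rule out that nearly all of these are extremely small. The proof of Theorem
\ref{thm:zeros} has to allow for this possibility.
\end{rem}

\subsection{The method}
Suppose that Theorem \ref{thm:log} fails. Then there are many small squares,
which we call \emph{holes}, on which $f$ is exponentially smaller than its
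largest term. A hole forces each locally dominant coefficient to have many
neighbours of comparable size. Hence the additive function
$\log\abs{\lambda_f(n)}$ is concentrated in many short intervals. The theorem
of Matom\"aki and Radziwi\l\l{} \cite{MR} then shows that
$\abs{\lambda_f(p)}$ is close to $p^\gamma$ for most primes $p$, where $\gamma$
is bounded. The relation $\lambda_f(p^2)=\lambda_f(p)^2-1$ now puts
$\abs{\lambda_f(p^2)}$ far from $p^{2\gamma}$. Using this we find, in a suitable
residue class, a dominant coefficient with no comparable neighbours, which is a
contradiction. The power saving for the exceptional set in \cite{MR} is
essential to the argument.

Several ingredients come from earlier work. Compactness of subharmonic
functions was used for such questions by Shiffman and Zelditch \cite{SZ} and by
Rudnick \cite{Rud}. It was pointed out in \cite{LMR} that an exponentially weak
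lower bound for the mass would be enough for the zeros. The connection between
zeros of a power series and gaps in the spectrum of its coefficients is
developed in \cite{BNS,BBS}, under hypotheses on correlations which are not
available here. Our Lemma \ref{lem:thick} is a finite relative of Fabry's gap
theorem. The passage from concentration to approximation by $\gamma\log n$ goes
back to Erd\H os, and we follow the argument of Hal\'asz and Ruzsa \cite{Ruz}.
The Matom\"aki--Radziwi\l\l{} theorem was applied to additive functions by
Mangerel \cite{Man}.

Theorem \ref{thm:mass} combines Holowinsky's sieve method \cite{Hol}, which he
noted applies to most forms by zero density estimates, with a log-free estimate
of that kind. The use of a narrow zero-free region for short sums is in the
spirit of \cite{GrS2}, and the use of three prime factors is in the spirit of
\cite{GHS}.

Section \ref{sec:short} concerns the size of Hecke eigenvalues in short
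intervals. In Section \ref{sec:holes} we reduce Theorem \ref{thm:zeros} to
Theorem \ref{thm:log}, and the latter to a statement about holes. Section
\ref{sec:proof} completes the proof of both theorems. Section \ref{sec:mass},
which can be read independently, contains the proof of Theorem \ref{thm:mass}.

\section{The size of Hecke eigenvalues in short intervals}\label{sec:short}

We write $\lambda=\lambda_f$ and
\[
 g(n)=\log\abs{\lambda(n)}\in[-\infty,\infty).
\]
This is an additive function. Whenever $g(n)=-\infty$, we give the value $0$ to
$e^{itg(n)}$ and to $\phi(g(n))$, for any $\phi$ vanishing at infinity. Deligne's
bound and the Hecke relations give $\abs{\lambda(n)}\le\tau(n)$, the number of
divisors of $n$, and
\begin{equation}\label{hecke}
 \lambda(p^2)=\lambda(p)^2-1,\qquad
 \max\bigl(\lvert\lambda(p^j)\rvert,\lvert\lambda(p^{j+1})\rvert\bigr)\ge\tfrac12 .
\end{equation}
The inequality follows from
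$\lambda(p^j)^2-\lambda(p)\lambda(p^j)\lambda(p^{j+1})+\lambda(p^{j+1})^2=1$.
All constants in this section are independent of $f$.

Let $N$ be large. For multiplicative functions bounded by $1$ we put
\[
 \D(F,G)^2=\sum_{p\le N}\frac{1-\Re F(p)\overline{G(p)}}{p}.
\]
We use three standard facts, see \cite{GrS1,GHS}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $\D$ satisfies the triangle inequality, and
$\D(F_1F_2,G_1G_2)\le\D(F_1,G_1)+\D(F_2,G_2)$.
\item\label{D2} If $\chi$ is a Dirichlet character of fixed modulus,
$\abs T\le N^2$ and $\D(\chi,n^{iT})\ll1$, then $\chi$ is principal and
$T\ll1/\log N$. (This follows from the Vinogradov--Korobov estimate.)
Conversely $T\ll1/\log N$ implies $\D(1,n^{iT})\ll1$.
\item\label{D3} (Hal\'asz) If $X\asymp N$ and
$\lvert\sum_{X<n\le2X}F(n)\rvert\gg X$, then $\D(F,n^{iT})\ll1$ for some $T\ll1$.
\end{enumerate}

The main input is \cite[Theorem 1.7]{MR}, which states the following. Let $F$
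be multiplicative with $\abs F\le1$, and let $t_F\in[-X,X]$ minimize
$\sum_{p\le X}(1-\Re F(p)p^{-it})/p$. If $2\le h\le X^{1/2}$ and
$0<\eta<10^{-3}$, then
\begin{multline}\label{MR}
 \abs{\frac1h\sum_{x<n\le x+h}F(n)-\frac1h\int_x^{x+h}u^{it_F}du\cdot
 \frac1X\sum_{X<n\le2X}F(n)n^{-it_F}}\\
 \le\eta+O\Bigl(\frac{\log\log h}{\log h}\Bigr)+(\log X)^{-1/360}
\end{multline}
for all but $O(X(h^{-\eta/15}+X^{-\eta^4/10^{16}}))$ integers $x\in[X,2X]$.

Given $A\ge2$, a \emph{block of length $h$} is an interval $I=(ih,(i+1)h]$ with
$i\in\Z$ which is contained in $[N/A,AN]$. We write
$\E_IF=h^{-1}\sum_{n\in I}F(n)$.

\begin{lem}\label{lem:MR}
Let $0<\eta<1$ and $A\ge2$. There are $c=c(\eta)\in(0,1)$ and $C=C(\eta,A)$ with
the following property. If $C\le h\le N/C$ and $F$ is multiplicative with
$\abs F\le1$, then all but $CNh^{-1-c}$ blocks $I$ of length $h$ satisfy:
\begin{enumerate}[label=(\alph*)]
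\item if $\abs{\E_IF}\ge\eta$, then $\D(F,n^{iT})\le C$ for some
$\abs T\le CN/h$;
\item if $\D(F,1)\le A$, then
$\lvert\E_IF-N^{-1}\sum_{n\le N}F(n)\rvert\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Every block lies in one of $O_A(1)$ intervals $[X,2X]$ with $X\asymp N$. We claim
that the left side of \eqref{MR} is at most $\eta/2$ for all but
$O(Nh^{-1-c})$ blocks $(x,x+h]$. For $h\le X^{1/2}$ this follows from
\eqref{MR} with a smaller $\eta$, because a bad block gives $\gg_\eta h$ bad
integers $x$. For larger $h$ we average \eqref{MR} over the subintervals of
length $X^{1/3}$ and use Markov's inequality.

In case (a), both factors of the main term in \eqref{MR} are $\gg\eta$ in
absolute value. The first gives $t_F\ll N/h$, and we apply \ref{D3} to the
second.

In case (b), \ref{D1} and \ref{D2} give $t_F\ll1/\log N$. So it is enough to
show that $S(x)=x^{-1}\sum_{n\le x}F(n)$ equals $S(N)+o(1)$ for $x\asymp N$. Fix
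a large $P$ and put $L=\sum_{p\le P}1/p$. The Tur\'an--Kubilius inequality and
the bound $\sum_{p\le P}\abs{1-F(p)}/p\ll_A L^{1/2}$ give
\[
 S(x)=\frac1L\sum_{p\le P}\frac{S(x/p)}p+O_A(L^{-1/2}).
\]
By the prime number theorem the sum equals
$\int_2^PS(x/u)(u\log u)^{-1}du+O(1)$. This changes by $O(1)$ when $x$ is
multiplied by a bounded factor. Since $L$ is arbitrarily large, (b) follows.
\end{proof}

We call a block $I$ of length $h$ a \emph{plateau} of level $a\in\R$, width $w$
and density $\delta$ if $g\le a+w$ throughout $I$, and $g(n)\ge a-w$ for at
least $\delta h$ integers $n\in I$. The next result shows that a single plateau
in general position constrains $g$ on the whole range.

\begin{prop}\label{prop:plateau}
Let $0<\delta<1$ and $A\ge2$. There are $c=c(\delta)\in(0,1)$ and
$C=C(\delta,A)$ with the following property. Given $C\le h\le N/C$ and $w\ge1$,
one can declare at most $CNh^{-1-c}$ blocks of length $h$ to be
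\emph{exceptional} in such a way that, if some non-exceptional block is a
plateau of level $a$, width $w$ and density $\delta$, then:
\begin{enumerate}[label=(\roman*)]
\item there is a real $\gamma$ with $\abs\gamma\le Cw$ and
\[
 \sum_{p\le N}\frac1p\min\Bigl(1,\frac{(g(p)-\gamma\log p)^2}{w^2}\Bigr)\le C;
\]
\item every non-exceptional block contains at least $\delta h/4$ integers $n$
with $\abs{g(n)-a}\le Cw$.
\end{enumerate}
The exceptional blocks do not depend on $a$.
\end{prop}

\begin{proof}
Implied constants may depend on $\delta$ and $A$. Put $\eta=\delta/20$ and
\[
 \Phi(u)=\int_{-1}^1(1-\abs t)e^{itu}dt=\Bigl(\frac{\sin(u/2)}{u/2}\Bigr)^2 .
\]
Then $0\le\Phi(u)\le\min(1,4/u^2)$, and $\Phi\ge0.9$ on $[-1,1]$.

\emph{Finding $\gamma$.} Let $F_t=e^{itg/w}$. Declare a block exceptional if
Lemma \ref{lem:MR}(a) fails for $F_t$ on a set of $t\in[-1,1]$ of measure greater
than $\eta$. By Fubini's theorem there are $O(Nh^{-1-c})$ such blocks.

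Let $I$ be a non-exceptional plateau. Then $\E_I\Phi((g-a)/w)\ge0.9\delta$, so
$\abs{\E_IF_t}\ge\eta$ on a set of measure at least $0.4\delta$. Since
$F_{-t}=\overline{F_t}$, there is a symmetric set $E\subset[-1,1]$ of measure at
least $\delta/4$ such that each $t\in E$ has a number $T(t)$ with
\begin{equation}\label{Tt}
 \D(F_t,n^{iT(t)})\ll1,\qquad T(t)\ll N/h .
\end{equation}

Every $t\in[-1,1]$ is a sum of $O(1)$ elements of $E$. To see this, choose
$t_1\in E$ with $t_1\ge\delta/10$. The image of $E$ in $\R/t_1\Z$ has relative
measure $\gg1$, so by Kneser's theorem a bounded number of copies of it add up
to the whole circle. We then add $O(1)$ copies of $\pm t_1$. By \ref{D1} we may
therefore define $T(t)$ so that \eqref{Tt} holds for all $t\in[-1,1]$.

By \ref{D1} and \ref{D2}, the bounded function $R(t)=T(t)-tT(1)$ satisfies
\[
 R(t+t')=R(t)+R(t')+O(1/\log N)
\]
whenever $t,t',t+t'\in[-1,1]$. Up to such an error, $R(t)$ equals $R(2t)/2$ for
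$0\le t\le1/2$, equals $-R(1-t)$ for $1/2\le t\le1$, and equals $-R(-t)$ for
$t<0$. Thus $\sup\abs R\le\frac12\sup\abs R+O(1/\log N)$, and so
$R\ll1/\log N$. With $\gamma=wT(1)$ and $g_0(n)=g(n)-\gamma\log n$ we obtain
\begin{equation}\label{gamma}
 \abs\gamma\le C_1wN/h,\qquad \D(e^{itg_0/w},1)\le C_1\quad(\abs t\le1),
\end{equation}
where $C_1=C_1(\delta,A)$. We now fix one $\gamma$ satisfying \eqref{gamma},
independently of $I$ and $a$. Averaging over $t$ gives the bound for the sum in
(i).

\emph{Comparing blocks.} By \eqref{gamma}, $\gamma\log n$ varies by $O(w)$ on a
block. So $I$ is a plateau for $g_0$, of some level $a_0$ and of width
$w_0=C_2w$, where $C_2=C_2(\delta,A)\ge1$. Let $p$ be the least prime exceeding
$8/\delta$. By \eqref{hecke} we can choose $q\in\{p,p^2\}$ with
$g(q)\ge-\log2$.

Declare a block $I'$ exceptional also if Lemma \ref{lem:MR}(b), applied with a
larger $A$ to $e^{itg_0/w_0}$, fails on $I'$ for a set of $t\in[-1,1]$ of measure
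greater than $\eta$, or does so on $q^{-1}I'$. This adds $O(Nh^{-1-c})$ blocks.
Assume that $I$ is still not exceptional. Let $I'$ be a non-exceptional block,
or let $I'=q^{-1}I$. Then
\[
 \E_{I'}\Phi\Bigl(\frac{g_0-a_0}{w_0}\Bigr)
 \ge\E_I\Phi\Bigl(\frac{g_0-a_0}{w_0}\Bigr)-8\eta\ge\frac\delta2 .
\]
Hence
\begin{equation}\label{many}
 \#\{n\in I':\abs{g_0(n)-a_0}\le5\delta^{-1/2}w_0\}\ge\delta\abs{I'}/4 .
\end{equation}

\emph{Bounding $\gamma$.} For $I'=q^{-1}I$, one of the integers $n$ in
\eqref{many} is prime to $p$. As $qn\in I$, we have
$g_0(q)+g_0(n)\le a_0+w_0$. Therefore $-\log2-\gamma\log q\le O(w)$, which gives
$\gamma\ge-O(w)$. If $\gamma\ge3w$, Deligne's bound would give $g_0\le-w$ at
every prime, contradicting the bound for the sum in (i). This proves (i).
Finally $\gamma\log n$ varies by $O(w)$ on all of $[N/A,AN]$, so \eqref{many}
gives (ii).
\end{proof}

\section{Comparing a cusp form with its largest term}\label{sec:holes}

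In this section and the next, $f$ and $H$ run through a sequence as in Theorem
\ref{thm:zeros}, and $A\ge2$ is fixed. We put
\[
 \ell=\frac{k-1}2,\qquad N=\frac{\ell}{2\pi H},\qquad D=\frac NH,\qquad
 \xi_y=\frac{\ell}{2\pi y}.
\]
Thus $N$ is the expected number of zeros in $B_H$, and $D$ is the expected
number in a Euclidean unit square at height $H$. The hypothesis $H=o(\sqrt k)$
says that $D\to\infty$.

\subsection{The largest term and the zeros}
For $\xi=\xi_y$ we have
\begin{equation}\label{Qdef}
 n^\ell e^{-2\pi ny}=(\xi/e)^\ell e^{-Q(n,\xi)},\qquad
 Q(n,\xi)=\ell\Bigl(\frac n\xi-1-\log\frac n\xi\Bigr)\ge0 .
\end{equation}
When $n,\xi\asymp N$,
\begin{equation}\label{Qsize}
 Q(n,\xi)\asymp\frac{(n-\xi)^2}D,\qquad
 \frac{\partial Q}{\partial n}(n,\xi)\ll\frac{\abs{n-\xi}}D .
\end{equation}
Let $n_y$ be the largest index attaining the maximum in $U(y)$. It maximizes
$g(n)-Q(n,\xi_y)$. The function $U$ is convex, with slope $-2\pi n_y$ almost
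everywhere, and $n_y$ is non-increasing.

\begin{lem}\label{lem:U}
Uniformly for $y\asymp H$ we have $U(y)=\ell\log(\xi_y/e)+o(k)$ and
$n_y\sim\xi_y$.
\end{lem}

\begin{proof}
By \eqref{Qdef} and Deligne's bound it suffices to show the following. For each
$\eta>0$, every large $\xi$ is within a factor $e^\eta$ of an integer $n$ with
$\abs{\lambda(n)}\gg_\eta1$.

Fix $\lceil8\log4/\eta\rceil$ disjoint triples of odd primes $p_1<p_2<p_3$ with
$\log(p_{i+1}/p_i)\in[\eta/8,\eta/4]$. By \eqref{hecke}, two primes of each
triple satisfy $\lvert\lambda(p^j)\rvert\ge1/2$ with the same $j\in\{1,2\}$. This
gives a pair of prime powers $q<q'$ with $\log(q'/q)\in[\eta/8,\eta]$. Start
from the product of all the $q$, and replace them by the $q'$ one at a time.
The resulting integers span a factor of at least $4$, in steps of at most
$e^\eta$. Now multiply by the powers $2^j$ with
$\lvert\lambda(2^j)\rvert\ge1/2$, whose consecutive ratios are at most $4$ by
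\eqref{hecke}.
\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:log} implies Theorem \ref{thm:zeros}]
Let $\psi$ be smooth with compact support in $\R/\Z\times(0,\infty)$. Then
\[
 \sum_{f(\rho)=0}M_H\psi(\rho)
 =\frac1{2\pi}\iint\log\abs f\,(\partial_x^2+\partial_y^2)M_H\psi\,dx\,dy .
\]
By Theorem \ref{thm:log} we may replace $\log\abs f$ by $U(y)$ with an error
$o(N)$. The term with $\partial_x^2$ then vanishes. Since
$\iint\lvert\partial_y^2M_H\psi\rvert\ll1/H$, Lemma \ref{lem:U} lets us replace
$U(y)$ by $\ell\log(\xi_y/e)$, again with an error $o(N)$. Integrating by parts
we find
\begin{equation}\label{vague}
 \frac1N\sum_{f(\rho)=0}M_H\psi(\rho)\longrightarrow\iint\psi\,\frac{dx\,dy}{y^2}.
\end{equation}

By Jensen's formula, $J(y)=\int_0^1\log\abs{f(x+iy)}dx$ is convex with right
derivative $-2\pi(1+\#\{\rho:\Im\rho>y\})$. The convex functions
$J(Hy)/\ell-\log(N/e)$ converge to $-\log y$ in $L^1_{\rm loc}$, so their right
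derivatives at $y=1$ converge to $-1$. Hence $B_H$ contains $(1+o(1))N$ zeros.
So no mass is lost in \eqref{vague} on $y>1$, and the theorem follows.
\end{proof}

\subsection{Holes}
Put $\beta=1/(6A)$. We consider the $O(H)$ strips
$S_j=\R/\Z\times[j\beta,(j+1)\beta]$ which meet $H/A\le y\le AH$, and we set
\[
 D_j=n_{(j-2)\beta}-n_{(j+3)\beta},\qquad
 \Delta_j=\iint_{S_j}\bigl\lvert\log\abs f-U\bigr\rvert\,dx\,dy .
\]
The intervals $(n_{(j+3)\beta},n_{(j-2)\beta})$ overlap at most five times, so
$\sum_jD_j\ll N$ by Lemma \ref{lem:U}.

\begin{lem}\label{lem:holes}
Suppose that Theorem \ref{thm:log} fails for our sequence and our $A$. After
passing to a subsequence, there are a fixed $r\in(0,1)$ and sets $\J$ of indices
with $\sum_{j\in\J}D_j\gg N$ such that the following holds for $j\in\J$. We have
$D_j\gg D$, and $S_j$ contains a square, with sides of length $r$ parallel to the
axes, on which
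\[
 \log\abs{f(x+iy)}\le U(y)-rD_j .
\]
\end{lem}

We call this square the \emph{hole} in $S_j$.

\begin{proof}
Let $(j-1)\beta<y<(j+2)\beta$. A term of the Fourier series whose index is at
distance $i$ from $[n_{(j+3)\beta},n_{(j-2)\beta}]$ is at most
$e^{U(y)-2\pi\beta i}$. Thus $\abs f\le(D_j+O(1))e^{U(y)}$. By Cauchy's
inequality, $\max_x\abs{f(x+iy)}\ge e^{U(y)}$.

Let $L_j$ be a supporting line of $U$ at $j\beta$, and put
\[
 u_j=\frac{\log\abs f-L_j}{D_j+1},\qquad W_j=\frac{U-L_j}{D_j+1}.
\]
After a vertical translation these are functions on one fixed open strip. The
$W_j$ are non-negative and $2\pi$-Lipschitz, and each vanishes somewhere. The
$u_j$ are subharmonic and uniformly bounded above, and their maximum on every
horizontal circle is non-negative. By \cite[Theorem 4.1.9]{Hor} they form a
precompact family in $L^1_{\rm loc}$. In particular $\Delta_j\ll D_j+1$.

For $\e>0$ let $\J$ consist of the $j$ with $D_j\ge\e D$ and
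$\Delta_j\ge\e D_j$. The other $j$ contribute $O(\e N+H)$ to $\sum\Delta_j$, and
$H=o(N)$. So for small fixed $\e$ we have $\sum_\J D_j\gg N$ along a subsequence.

Take any sequence of indices $j\in\J$ with $k\to\infty$, along which $u_j\to u$
in $L^1_{\rm loc}$, with $u$ subharmonic, and $W_j\to W$ uniformly. Since
$D_j\to\infty$ we have $u\le W$. Since $\Delta_j\ge\e D_j$ we have $u<W$ at some
interior point of the translated strip $S_j$. By upper semicontinuity
$u\le W-2r$ on a closed square of side $r$ in this strip, for some $r>0$. By
Hartogs' lemma \cite[Theorem 4.1.9]{Hor}, eventually $u_j\le W_j-r$ on this
square. Every sequence of indices has a subsequence of this kind, so a single
$r$ works for all $j\in\J$ once $k$ is large.
\end{proof}

The next lemma describes the effect of a hole on the coefficients. It will be
important that $\delta$ does not depend on $\alpha$.

\begin{lem}\label{lem:thick}
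Let $0<r<1$ and $0<\alpha<1$. There are $\delta=\delta(r)\in(0,1)$ and
$h_0=h_0(r,\alpha)$ with the following property. Let $h\ge h_0$, and let
$P(x)=\sum_{j\in\Z}b_je(jx)$ be absolutely convergent, with $\abs{b_0}=1$ and
$\abs{b_j}\le\exp(\abs j^\alpha)$. If $\abs P\le e^{-h}$ on an interval of length
$r$, then $\abs{b_j}\ge e^{-h}$ for at least $\delta h$ integers $j$ with
$0<\abs j\le h$.
\end{lem}

\begin{proof}
We may assume that the interval is $[-r/2,r/2]$. Put $b=5e/r$,
$\delta=r/(8b)$, $s=\lceil\delta h\rceil$ and $v=r/(2s)$. Suppose that the set
$\mathcal S$ of $j$ in question has at most $s$ elements, and let
\[
 \Pi(u)=\Bigl(\frac{\sin vu}{vu}\Bigr)^{2s}\prod_{j\in\mathcal S}\Bigl(1-\frac uj\Bigr).
\]
For real $u$ we have $\abs{1-u/j}\cdot\abs{\sin(vu)/(vu)}\le1+1/(v\abs j)$. The
$i$-th smallest $\abs j$ is at least $i/2$, and
$\prod_{i\le s}(1+4s/(ri))\le(5s/r)^s/s!\le b^s$. Therefore
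\[
 \abs{\Pi(u)}\le b^s\min\bigl(1,\abs{vu}^{-s}\bigr).
\]
For large $h$ we have $s\le2\delta h$. Hence $b^s\le e^{h/2}$, and
$\abs{\Pi(u)}\le2^{-s}$ for $\abs u\ge h$.

Fix a Gevrey bump function $\phi$, supported in $[-r/4,r/4]$, such that
$\hat\phi(u)=\int\phi(x)e(ux)dx$ satisfies $\hat\phi(0)=1$ and
$\hat\phi(u)\ll\exp(-\abs u^{(1+\alpha)/2})$. Then $\Pi\hat\phi=\hat\omega$,
where $\omega$ is supported in $\abs x\le r/4+r/(2\pi)<r/2$ and
$\omega\ll b^s$. Thus
\[
 \sum_jb_j\Pi(j)\hat\phi(j)=\int P\omega\ll e^{-h/2}.
\]
On the left, the term $j=0$ has modulus $1$ and the terms with $j\in\mathcal S$
vanish. The other terms with $\abs j\le h$ contribute $O(e^{-h/2})$, and those
with $\abs j>h$ contribute $O(2^{-s})$. This is impossible for large $h$.
\end{proof}

\section{Small scale equidistribution of zeros around infinity}\label{sec:proof}

We now prove Theorem \ref{thm:log}. Suppose that it fails. Let $r$ and $\J$ be as
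in Lemma \ref{lem:holes}, and let $\delta=\delta(r)$ be as in Lemma
\ref{lem:thick}. Implied constants may depend on the sequence, but not on $k$,
and $k$ is always sufficiently large. We use Section \ref{sec:short} with $A$
replaced by $20A$.

\subsection{The position of the largest term}
For $j\in\J$ choose a height $y_j$ of the hole in $S_j$, and put
\[
 d_j=D_j+\lvert n_{y_j}-\xi_{y_j}\rvert .
\]
If most $\lambda(n)$ are very small, $d_j$ might be much larger than $D$. We
first show that this cannot account for the holes.

\begin{lem}\label{lem:position}
After passing to a subsequence, there are $\gg H$ indices $j\in\J$ with
$d_j\ll D$.
\end{lem}

\begin{proof}
If not, then for each fixed $K$ the indices with $d_j\le KD$ contribute $o(N)$ to
$\sum_\J D_j$. Shrinking $\J$, we may then assume that
$\min_\J d_j/D\to\infty$, while still $\sum_\J D_j\gg N$.

Let $h_j=r_1D_j$, where $r_1\le r$ is fixed and so small that
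$h_j\le N/(10A)$. Apply Lemma \ref{lem:thick}, with $\alpha=1/2$, to
$f(x+iy_j)$ divided by its largest term. We get $\delta h_j$ integers $n$ within
$h_j$ of $n_{y_j}$ at which $g(n)-Q(n,\xi_{y_j})$ is within $h_j$ of its
maximum. At least half of them satisfy
$\lvert n-\xi_{y_j}\rvert\ge\delta h_j/5$, and for these
$\lvert n-\xi_{y_j}\rvert\asymp d_j$. Let $\mathcal T$ be the set of all these
integers, as $j$ runs over $\J$.

Every point of $(n_{(j+3)\beta},n_{(j-2)\beta})$ has $\gg D_j$ elements of
$\mathcal T$ within distance $2D_j$. The union of these intervals has measure
$\gg N$. So the Hardy--Littlewood maximal inequality gives
$\abs{\mathcal T}\gg N$.

For each $n\in\mathcal T$ choose one $j$ from which it arises. Put
$\xi(n)=\xi_{y_j}$, and let $d(n)$ be the power of $4$ in $[d_j,4d_j)$. Then
$\abs{n-\xi(n)}\asymp d(n)$, and
\begin{equation}\label{support}
 g(n')\le g(n)+Q(n',\xi(n))-Q(n,\xi(n))+d(n)\qquad\text{for all }n'\ge1 .
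\end{equation}

Let $I(n)$ be the block of length $d(n)^{1/2}$ containing $n$. Call $n$
\emph{sparse} if $I(n)$ contains fewer than $\delta'\abs{I(n)}$ integers
$n'\in\mathcal T$ with $d(n')\le d(n)$. Any two of the blocks $I(n)$ are nested
or disjoint. The maximal ones among those with $n$ sparse cover all sparse
integers, and each such $I(n)$ contains fewer than $\delta'\abs{I(n)}$ of them.
So there are $O(\delta'N)$ sparse integers. We fix $\delta'>0$ so small that
$\gg N$ elements of $\mathcal T$ are not sparse.

Let $n$ be one of these, and let $d=d(n)$. We apply \eqref{support} and
\eqref{Qsize} to $n$, and also to each $n'\in I(n)\cap\mathcal T$ with
$d(n')\le d$. This shows that $I(n)$ is a plateau of level $g(n)$, density
$\delta'$ and width
\[
 w=C'(d+d^{3/2}/D)=o(d^2/D),
\]
where $C'$ is a constant. On the other hand, \eqref{support} and \eqref{Qsize}
give $g(n)-g(n')\gg d^2/D$ whenever $\abs{n'-\xi(n)}\le\theta d$, for a small
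constant $\theta>0$.

By Proposition \ref{prop:plateau}(ii), either $I(n)$ is exceptional, or all
blocks of the same length in $[\xi(n)-\theta d,\xi(n)+\theta d]$ are exceptional.
In both cases the maximal function of the union of the exceptional blocks is
$\gg1$ on $[n-1,n]$. Hence the number of such $n$ with $d(n)=d$ is
$O(Nd^{-c(\delta')/2})$. Summing over the powers of four $d\ge D$ gives $o(N)$,
a contradiction.
\end{proof}

\subsection{Dominant coefficients}
Let $\X$ be the set of integers $m$ such that $y=\ell/(2\pi m)$ is a height of one
of the holes given by Lemma \ref{lem:position}. Then $\X$ is a union of intervals
of integers of length $\gg D$, and $\abs\X\gg N$. For $m\in\X$, the largest
coefficient of the series
\begin{equation}\label{series}
 \sum_{n\ge1}\lambda(n)e^{-Q(n,m)}e(nx)
\end{equation}
has index $m+O(D)$. On an interval of length $r$ the series is at most
$e^{-r_2D}$ times this coefficient in absolute value, where $r_2>0$ is fixed.

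Let $c=c(\delta/3)$ be the exponent in Proposition \ref{prop:plateau}, and put
\[
 \kappa=c/10,\qquad\alpha=1-\kappa,\qquad h_0=h_0(r,\alpha).
\]
For $m\in\X$ let $m^*$ be an integer maximizing
\[
 \Xi_m(n)=g(n)-Q(n,m)-\abs{n-m}^\alpha .
\]
Comparison with $n=m$ gives
\begin{equation}\label{above}
 g(m^*)\ge g(m)+\abs{m^*-m}^\alpha .
\end{equation}
Next compare with the index $n_y$ of the largest coefficient of \eqref{series}.
This shows that $\abs{m^*-m}\le\abs{n_y-m}\ll D$, that $m^*\sim m$, and that the
coefficient of index $m^*$ is at least $e^{-O(D^\alpha)}$ times the largest one.

Since $\abs u^\alpha$ is subadditive, \eqref{series} divided by its term of index
$m^*$ satisfies the hypotheses of Lemma \ref{lem:thick} for every
$h\in[h_0,D^\alpha]$. By \eqref{Qsize}, $Q(\cdot,m)$ has bounded slope within
distance $O(D)$ of $m$. So there is a constant $C_3\ge1$ such that, for
$h_0\le h\le D^\alpha$,
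\begin{equation}\label{thick}
\begin{aligned}
 g(m^*+j)&\le g(m^*)+C_3h&&\text{for all }\abs j\le2h,\\
 g(m^*+j)&\ge g(m^*)-C_3h&&\text{for at least $\delta h$ values }0<\abs j\le h .
\end{aligned}
\end{equation}
In particular some block $I_h(m)\subset[m^*-2h,m^*+2h]$ of length $h$ is a
plateau of level $g(m^*)$, width $C_3h$ and density $\delta/3$. From now on
`exceptional' refers to these parameters. We write $\PP$ for the uniform
probability measure on $\X$.

\begin{lem}\label{lem:tails}
There are real numbers $a$ and $\gamma$, depending on $k$, and constants
$C_4,\delta_1>0$ such that $\gamma\ll1$ and, with $g_0(n)=g(n)-\gamma\log n$,
\begin{gather}
 \sum_{p\le N}\frac{\min(1,g_0(p)^2)}p\ll1,\label{findist}\\
 \PP(\abs{g(m)-a}\le C_4)\ge2\delta_1 .\label{bulk}
\end{gather}
Moreover, for each fixed $t\ge1$ and all large $k$,
\begin{equation}\label{tails}
 \PP(\abs{m^*-m}\ge t)\ll t^{-c/2},\qquad\PP(g(m)>a+t)\ll t^{-c/2},
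\end{equation}
with implied constants independent of $t$.
\end{lem}

\begin{proof}
Let $d\le\abs{m^*-m}<2d$, where $d$ is a large power of $2$, and put
$h=d^{1-2\kappa}$. Since $d\ll D$ we have $h\le D^\alpha$. Suppose that neither
$I_h(m)$ nor the block of length $h$ containing $m$ is exceptional. By
Proposition \ref{prop:plateau}(ii), the latter contains an $n$ with
$\Xi_m(n)\ge g(m^*)-O(h)$. But $\Xi_m(m^*)\le g(m^*)-d^\alpha$, which for large
$d$ contradicts the choice of $m^*$. So $m$ is within $O(d)$ of an exceptional
block, and the number of such $m$ is
\[
 \ll dNh^{-1-c}=Nd^{2\kappa-c(1-2\kappa)}\le Nd^{-c/2}.
\]
Summing over $d$ gives the first bound in \eqref{tails}.

For large fixed $h$, let $\X_h$ be the set of $m\in\X$ such that
$\abs{m^*-m}\le h$ and $I_h(m)$ is not exceptional. Then
$\PP(\X_h)=1-O(h^{-c/2})$. If $m_1,m_2\in\X_h$, then $I_h(m_2)$ contains an $n$
with $g(n)\ge g(m_1^*)-O(h)$, while $g(n)\le g(m_2^*)+C_3h$. By symmetry
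$g(m_1^*)=g(m_2^*)+O(h)$.

Fix $h_1$ so large that $\PP(\X_h)>1/2$ for each fixed $h\ge h_1$, and that the
exceptional blocks of length $h_1$ cover less than half of $\X$. Choose
$m_1\in\X_{h_1}$ and put $a=g(m_1^*)$. Since $\X_h$ meets $\X_{h_1}$, we get from
\eqref{above} that $g(m)\le g(m^*)\le a+O(h)$ for all $m\in\X_h$. This is the
second bound in \eqref{tails}. The remaining claims follow from Proposition
\ref{prop:plateau} applied to $I_{h_1}(m_1)$.
\end{proof}

\subsection{Residue classes}
We need these estimates in residue classes, with constants independent of the
modulus. Let $q$ be a fixed product of cubes of distinct primes, with
$\sum_{p\mid q}1/p\le\delta_1$. Let $e$ be $1$ or the square of a prime dividing
$q$. We say that a class $\mathcal A$ modulo $q$ has \emph{type} $e$ if
$(n,q)=e$ for $n\in\mathcal A$. Let $\PP_{\mathcal A}$ be the uniform probability
measure on $\X\cap\mathcal A$.

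\begin{lem}\label{lem:classes}
If $\mathcal A$ has type $e$, then
\begin{equation}\label{class-bulk}
 \PP_{\mathcal A}\bigl(g(n)\ge a+g_0(e)-C_5\bigr)\ge\delta_1-o(1).
\end{equation}
If $t\in\R$ and $T\ge1$ are fixed and $g_0(e)\le t-T$, then
\begin{equation}\label{class-tail}
 \PP_{\mathcal A}\bigl(g(n)\ge a+t\bigr)\le C_5T^{-c/2}+o(1).
\end{equation}
The constant $C_5$ is independent of $q$, $\mathcal A$, $t$ and $T$.
\end{lem}

\begin{proof}
Let $F=e^{isg_0}$ with $s\in\R$ fixed. By \eqref{findist}, $\D(F,1)\ll_s1$. As
$n$ runs over $\mathcal A$, the quotient $n/e$ runs over a reduced class modulo
$q/e$, and $q/e$ has the same prime factors as $q$. We detect this class with
Dirichlet characters $\chi$. Up to $o(N)$ integers, the range of $n/e$ is a
union of blocks of length $\sqrt D$.

By Lemma \ref{lem:MR}(a), \ref{D1} and \ref{D2}, the non-principal characters
contribute $o(1)$. We apply Lemma \ref{lem:MR}(b) to the principal character.
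It follows that the mean of $F(n/e)$ over $\X\cap\mathcal A$ is
\[
 \frac q{\varphi(q)}\,\frac1N\sum_{n\le N,\ (n,q)=1}F(n)+o(1).
\]
The main term depends neither on $\mathcal A$ nor on $e$. By Fourier inversion,
for any fixed $\phi\in C_c^\infty(\R)$ and uniformly in $b\in\R$, the mean of
$\phi(g_0(n/e)-b)$ over $\X\cap\mathcal A$ therefore differs by $o(1)$ from the
mean of $\phi(g_0(n)-b)$ over the $n\in\X$ prime to $q$.

The integers prime to $q$ make up a proportion at least $1-\delta_1-o(1)$ of
$\X$. For them $g(n)=g_0(n)+\gamma\log N+O(1)$, while on $\mathcal A$ we have
$g(n)=g_0(n/e)+g_0(e)+\gamma\log N+O(1)$. So \eqref{bulk} gives
\eqref{class-bulk}. In the same way \eqref{tails} bounds
$\PP_{\mathcal A}(a+t\le g(n)\le a+t')$ by $O(T^{-c/2})+o(1)$, for each fixed
$t'$. Finally $\PP_{\mathcal A}(g(n)>a+t')\ll q\,t'^{-c/2}$ directly from
\eqref{tails}. Taking $t'$ large gives \eqref{class-tail}.
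\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Pass to a subsequence along which $\gamma$ converges to some $\gamma_\infty$, and
each $\lambda(p)$ converges to some $\lambda_\infty(p)$. By \eqref{findist} there
is an infinite sequence of primes along which
$\abs{\lambda_\infty(p)}\sim p^{\gamma_\infty}$. Deligne's bound forces
$\gamma_\infty\le0$. By \eqref{hecke},
\[
 \lim_{k\to\infty}g_0(p^2)=\log\lvert\lambda_\infty(p)^2-1\rvert-2\gamma_\infty\log p .
\]
Along our sequence of primes this tends to $-\infty$ if $\gamma_\infty=0$, and to
$+\infty$ if $\gamma_\infty<0$.

Let $R\ge h_0$ be a large power of $2$, and let $T$ and $P$ be large in terms of
$R$. We choose a class $\mathcal A$ and a number $t_0\ge0$, using only primes
greater than $P$.
\begin{itemize}
\item If $\gamma_\infty=0$, take distinct primes $p_j$ for $0<\abs j\le R$ with
$g_0(p_j^2)\le-T$ for large $k$. Let $q=\prod p_j^3$, define $\mathcal A$ by
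$m+j\equiv p_j^2\pmod{p_j^3}$ for all these $j$, and put $t_0=0$.
\item If $\gamma_\infty<0$, take one prime $p$ with $g_0(p^2)\ge T$ for large
$k$. Let $q=p^3$, define $\mathcal A$ by $m\equiv p^2\pmod{p^3}$, and put
$t_0=T$.
\end{itemize}
In both cases $\mathcal A+j$ has a type $e_j$ for every $\abs j\le R$, and
\begin{equation}\label{types}
 g_0(e_0)\ge t_0,\qquad g_0(e_j)\le t_0-T\le0\quad(0<\abs j\le R).
\end{equation}
Call $j\ne0$ \emph{usable} if $\abs j\le R$ or $\mathcal A+j$ has type $1$. For
fixed $j$, the sets $\X+j$ and $\X$ differ by $o(N)$ elements. So for usable $j$
we may apply Lemma \ref{lem:classes} to $g(m+j)$, with $m\in\X\cap\mathcal A$.

Let $\mathcal G$ be the set of $m\in\X\cap\mathcal A$ with
$g(m)\ge a+t_0-C_5$. By \eqref{class-bulk},
$\PP_{\mathcal A}(\mathcal G)\ge\delta_1-o(1)$. We remove two small parts of
$\mathcal G$.

First suppose that $m\in\mathcal G$ and $d\le\abs{m^*-m}<2d$, where $d\ge R$ is a
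fixed power of $2$. Put $h=d^{1-2\kappa}$. By \eqref{above} and \eqref{thick}
there are $\delta h$ integers $j$, lying in a subinterval of $[-3d,3d]$ of length
$2h$, with
\[
 g(m+j)\ge a+d^\alpha/2 .
\]
A non-zero unusable $j$ has $\abs j\ge P-R$, and there are at most $2R(1+3h/P)$
of them in such an interval. If there are any, then $3d\ge P-R$, so that $h$ is
large in terms of $R$. Hence at least $\delta h/2$ of our integers $j$ are
usable. By \eqref{class-tail} and Markov's inequality, these $m$ have
$\PP_{\mathcal A}$-measure
\[
 \ll\frac dh\,d^{-\alpha c/2}+o(1)\le d^{-c/4}+o(1).
\]
We use this for $d<d'$, where $d'$ is fixed and large in terms of $q$. The $m$
with $\abs{m^*-m}\ge d'$ have measure $O(q\,d'^{-c/2})$ by \eqref{tails}.
Altogether
\begin{equation}\label{far}
 \PP_{\mathcal A}(m\in\mathcal G,\ \abs{m^*-m}\ge R)\ll R^{-c/4}+o(1),
\end{equation}
with an implied constant independent of $R$, $T$ and $P$.

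Secondly, by \eqref{class-tail} and \eqref{types},
\begin{equation}\label{near}
 \PP_{\mathcal A}\Bigl(\max_{0<\abs j\le R}g(m+j)\ge a+t_0-C_5-C_3h_0\Bigr)
 \ll RT^{-c/2}+o(1).
\end{equation}

Choose $R$, and then $T$ and $P$, so that the probabilities in \eqref{far} and
\eqref{near} are both less than $\delta_1/3$ for large $k$. Then there is an
$m\in\mathcal G$ with $\abs{m^*-m}<R$ and
\[
 g(m+j)<g(m)-C_3h_0\qquad\text{for all }0<\abs j\le R .
\]
By \eqref{above} we must have $m^*=m$. This contradicts the second line of
\eqref{thick} with $h=h_0$. Theorems \ref{thm:log} and \ref{thm:zeros} are
proved.
\end{proof}

\begin{rem}
Theorem \ref{thm:log} also gives $\sum_{f(\rho)=0}\phi_k(\rho)=o(k/H)$ for any
functions $\phi_k$ supported at height $\asymp H$ which have bounded Euclidean
$C^2$-norm and mean zero on each horizontal circle. Such functions may oscillate
in both directions on the hyperbolic scale $1/H$. This scale can be any multiple,
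tending to infinity, of the mean spacing $k^{-1/2}$ of the zeros.
\end{rem}

\section{Mass equidistribution with boundedly many exceptions}\label{sec:mass}

Put $\LL=\log k$. We call $f$ \emph{$Z$-regular} if $L(s,\sym^2f)L(s,\sym^4f)$ has
no zero with $\Re s\ge1-Z/\LL$ and $\abs{\Im s}\le k$.

\begin{lem}\label{lem:density}
For each $Z\ge1$, all but $O_Z(1)$ eigenforms of weight in $[K,K^2]$ are
$Z$-regular.
\end{lem}

\begin{proof}
The lifts $\sym^2f$ and $\sym^4f$ are cuspidal automorphic \cite{GJ,Kim,KS}. They
have trivial central character and analytic conductor $O(k^4)$, and they satisfy
the Ramanujan conjecture. For the family of such representations of
$\mathrm{GL}_n$ with analytic conductor at most $C$, the total number of zeros
with $\Re s\ge\sigma$ and $\abs{\Im s}\le T$ is $\ll_n(CT)^{O_n(1-\sigma)}$, see
\cite{BTZ,HT}. So only $O_Z(1)$ of our lifts have a zero in the region in
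question.

In level one, $\sym^2f$ determines $f$ \cite{Ram}. It remains to see that only
boundedly many forms $f_1,\dots,f_m$ can have the same symmetric fourth power. Put
$A_i=\lambda_{f_i}(p^2)\ge-1$. Since $\lambda_{f_i}(p^4)=A_i^2-A_i-1$, we have
$A_i\in\{A_1,1-A_1\}$. So all the $A_i$ are equal when $A_1>2$. By the Sato--Tate
theorem \cite{BGHT} this happens for a set of primes whose density is a positive
absolute constant. But by Rankin--Selberg theory the Dirichlet mean of
$(A_1+\dots+A_m)^2$ over the primes is $m$. Hence $m^2\ll m$.
\end{proof}

Theorem \ref{thm:mass} follows from this lemma and the next result, since
$\nu(M_H\psi)=\nu(\psi)/H$.

\begin{thm}
Let $0<\e<1$. Let $f$ run through $Z$-regular eigenforms, where $k,Z\to\infty$,
and let $1\le H\le k^{1-\e}$. Then $H\mu_f(M_H\psi)\to\nu(\psi)$ for every
continuous $\psi$ with compact support in $B_1$.
\end{thm}

\begin{proof}
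We may assume that $Z\le\LL^{1/2}$.

\emph{Consequences of regularity.} Let $L(s)=L(s,\sym^jf)$ with $j\in\{2,4\}$.
Let $\abs{\Re s-1}\le Z/(2\LL)$ and $\abs{\Im s}\le2\LL$, and put
$s_1=1+Z/\LL+i\Im s$. For the zeros $\rho$ with $\abs{s-\rho}<1$, regularity
gives
\[
 \abs{\frac1{s-\rho}-\frac1{s_1-\rho}}\ll\Re\frac1{s_1-\rho}.
\]
The partial fraction formula \cite[Proposition 5.7]{IK} at $s$ and at $s_1$,
together with Deligne's bound at $s_1$, now shows that $L'(s)/L(s)\ll\LL$.

Thus, for $\abs t\le\LL$, the functions
$G(z)=\LL^{-1}(L'/L)(1+it+z/\LL)$ are uniformly bounded on $\abs z\le Z/2$. Any
limit of them is a bounded entire function, and it is $O(1/\Re z)$ for $\Re z>0$.
By Liouville's theorem $G\to0$ locally uniformly in $z$, and uniformly in $t$.

We draw two conclusions. First, put $c_f=L(1,\sym^2f)/\zeta(2)$ and
$\sigma=1+1/\LL$, and let
\[
 F(s)=\sum_{n\ge1}\frac{\lambda(n)^2}{n^s}=\frac{\zeta(s)L(s,\sym^2f)}{\zeta(2s)} .
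\]
Integrating $G$ we find
\begin{equation}\label{Fnear}
 F(\sigma+it)\sim c_f\,\zeta(\sigma+it)\qquad\text{for }t\ll1/\LL .
\end{equation}
Let $X=(k-1)/(4\pi H)$, so that $\log X\asymp\LL$. Taking $t=0$ gives
\begin{equation}\label{cf}
 c_f\LL\asymp F(\sigma)\asymp\exp\Bigl(\sum_{p\le X}\frac{\lambda(p)^2}p\Bigr)\ge1 .
\end{equation}
Secondly, consider the measure with mass $\LL^{-1}\lambda(p^j)p^{-1-it}\log p$ at
each point $\log p/\LL$. Its Laplace transform is $-G(z)+o(1)$. By Deligne's
bound every vague limit of these measures has a bounded density. This density
has Laplace transform zero, so it vanishes. Hence, for fixed $0<u<v$,
\begin{equation}\label{primes}
 \sum_{k^u<p\le k^v}\frac{\lambda(p^j)}{p^{\sigma+it}}=o(1)
 \qquad(j\in\{2,4\},\ \abs t\le\LL).
\end{equation}

\emph{Unfolding.} By positivity and uniform approximation we may assume that
$\psi=V(y)e(hx)$, with $h\ge0$ and $V\ge0$ smooth. We unfold as in
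\cite[Section 3]{NPR}. If $Y$ is a gamma distributed variable of mean $1$ and
variance $1/(k-1)$, then
\[
 H\mu_f(M_H\psi)=\frac3{\pi c_fX}\sum_{n\ge1}\lambda(n)\lambda(n+h)
 \Bigl(\frac{\sqrt{n(n+h)}}{n+h/2}\Bigr)^{k-1}\E\,V\Bigl(\frac{XY}{n+h/2}\Bigr).
\]
Replacing $Y$ by $1$ changes the expectation by $O(k^{-1/2}(1+n/X)^{-2})$. By
Deligne's bound and \eqref{cf} the total error is $o(1)$.

\emph{The case $h>0$.} The sieve bound of Nair and Tenenbaum \cite{NT} and
\eqref{cf} give
\begin{align*}
 \sum_{n\le X}\abs{\lambda(n)\lambda(n+h)}
 &\ll_hX\exp\Bigl(\sum_{p\le X}\frac{2\abs{\lambda(p)}-2}p\Bigr)\\
 &\ll c_fX\exp\Bigl(-\sum_{p\le X}\frac{(\abs{\lambda(p)}-1)^2}p\Bigr).
\end{align*}
We have $9(\abs{\lambda(p)}-1)^2\ge\lambda(p^2)^2=1+\lambda(p^2)+\lambda(p^4)$.
Apply \eqref{primes} with $v=\e/2$ and $u$ arbitrarily small. The last sum over
primes tends to infinity, so $H\mu_f(M_H\psi)\to0=\nu(\psi)$.

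\emph{The case $h=0$.} Since $\sum_nV(X/n)\sim X\int V(y)y^{-2}dy$, it is enough
to show that
\begin{equation}\label{diagonal}
 \sum_n\lambda(n)^2V(X/n)=c_f\sum_nV(X/n)+o(c_fX).
\end{equation}
Let $\mathcal P$ be the set of primes in $(k^u,k^v]$, with $v=\e/2$ and $u$ small.
Let $\Omega(n)$ be the number of prime factors of $n$ in $\mathcal P$, counted
with multiplicity. By Shiu's bound \cite{Shiu}, \eqref{cf} and \eqref{primes},
the $n$ with $\Omega(n)\le2$ contribute to the left side of \eqref{diagonal}
\begin{align*}
 &\ll\sum_{n\le X}\lambda(n)^22^{-\Omega(n)}
 \ll\frac X{\log X}\exp\Bigl(\sum_{p\le X}\frac{\lambda(p)^2}p
 -\sum_{p\in\mathcal P}\frac{\lambda(p)^2}{2p}\Bigr)\\
 &\ll c_fX(u/v)^{1/2}.
\end{align*}

Put $P(s)=\sum_{p\in\mathcal P}\lambda(p)^2p^{-s}$ and
$E(z)=1-e^{-z}(1+z+z^2/2)$. On the line $\Re s=\sigma$, the part of $F(s)$ coming
from $\Omega(n)\ge3$ equals $F(s)(E(P(s))+O_u(k^{-u}))$. So these $n$ contribute
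\begin{equation}\label{integral}
 \frac1{2\pi i}\int_{(\sigma)}\tilde V(s)X^sF(s)E(P(s))\,ds+o(c_fX),
\end{equation}
where $\tilde V(s)=\int V(y)y^{-s-1}dy$. On this line $F(s)\ll c_f\LL$ and
$E(P(s))\ll_u\abs{P(s)}^3$. As $\tilde V$ decays rapidly, the range
$\abs{\Im s}>\LL$ is negligible. For $\abs t\le\LL$, \eqref{primes} gives
\begin{equation}\label{Pnear}
 P(\sigma+it)=\sum_{p\in\mathcal P}p^{-\sigma-it}+o(1).
\end{equation}

Fix a large $R$. For $R/\LL\le\abs t\le\LL$, the prime number theorem shows that
\eqref{Pnear} is $O_u(1/R)+o(1)$. Gallagher's lemma and Chebyshev's bound give
$\int_T^{T+1}\abs{P(\sigma+it)}^2dt\ll_u1/\LL$, uniformly in $T$. So this range
contributes $O_u(c_fX/R)+o(c_fX)$ to \eqref{integral}.

All these estimates remain true if $\lambda(n)^2$ is replaced by $1$, $F$ by
$\zeta$ and $c_f$ by $1$. By \eqref{Fnear} and \eqref{Pnear}, the part
$\abs t\le R/\LL$ of \eqref{integral} equals $c_f$ times the corresponding part
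for the constant function, up to $o(c_fX)$. We let $k\to\infty$, then
$R\to\infty$, and finally $u\to0$. This gives \eqref{diagonal}.
\end{proof}

\end{document}
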